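\documentclass{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumerate}

\DeclareMathOperator{\Cliq}{Cliq}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\Cstar}{\mathrm{C}^*}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\oH}{\mathring{\mathcal{H}}}
\newcommand{\oK}{\mathring{\mathcal{K}}}
\newcommand{\oL}{\mathring{\mathcal{L}}}
\newcommand{\tbold}{\mathbf{t}}
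\newcommand{\uu}{\mathbf{u}}
\newcommand{\ww}{\mathbf{w}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Cowling--Haagerup constants of graph products]{Cowling--Haagerup constants of graph products of operator algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a simple graph and let $(A_v,\varphi_v)$, $v\in V\Gamma$, be unital $\Cstar$-algebras with GNS-faithful states. We show that the reduced graph product has the completely contractive approximation property (CCAP) as soon as each $A_v$ has the CCAP and each $\pi_{\varphi_v}(A_v)''$ has the wk-$*$ CCAP. This covers all nuclear $\Cstar$-algebras and strictly extends theorems of Ricard--Xu and Borst. The hypothesis is optimal: it is already necessary for the free product of $A_v$ with $C(\TT)$ to have the CCAP.

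The method works for all values of the Cowling--Haagerup constant. We show that the constant of a graph product of von Neumann algebras, or of discrete groups, is the supremum over the cliques of the products of the constants at the vertices. In particular, the free product of two weakly amenable groups is weakly amenable.
\end{abstract}
\maketitle

\section{Introduction}

A graph product is built from a family of objects indexed by the vertices of a simple graph $\Gamma$, by letting two of them commute when their vertices are adjacent and imposing no other relations. Green \cite{Green} introduced the construction for groups, and Caspers and Fima \cite{CF} introduced it for $\Cstar$-algebras and von Neumann algebras. Graphs without edges give free products, and complete graphs give direct or tensor products. This paper studies how finite-rank approximations of the identity pass from the vertex algebras to the graph product.

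Such approximations go back to Haagerup \cite{Haa79}, De Canni\`ere--Haagerup \cite{DH} and Cowling--Haagerup \cite{CH}. Their quality is measured by the Cowling--Haagerup constant, which we denote by $\Lambda(A)$ for a $\Cstar$-algebra and by $\Lambda_*(M)$ for a von Neumann algebra. The algebra has the (wk-$*$) completely bounded approximation property, or CBAP, if the constant is finite, and the (wk-$*$) CCAP if it equals $1$. For a discrete group $G$ the numbers $\Lambda(C_r^*(G))$ and $\Lambda_*(L(G))$ coincide \cite[Section 12.3]{BO}. Their common value is written $\Lambda(G)$, and $G$ is weakly amenable when it is finite.

Bo\.zejko and Picardello \cite{BP} showed that free products of amenable groups have constant $1$. Ricard and Xu \cite{RX} extended this to free products of groups with constant $1$, Freslon \cite{Freslon} to discrete quantum groups, and Reckwerdt \cite{Reck} to graph products of groups. Ricard and Xu also proved that a reduced free product of $\Cstar$-algebras has the CCAP if the approximating maps on the factors preserve the states and are close to state-preserving unital completely positive (u.c.p.) maps, in the cb-norm and in two $L_2$-norms. Borst \cite{Borst} calls this hypothesis a \emph{u.c.p.\ extension for the CCAP}. His main theorem, which is our starting point, says that it gives the CCAP for all reduced graph products. He also obtains the wk-$*$ CCAP for graph products of finite-dimensional von Neumann algebras.

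These results have two limitations. First, the extra hypothesis is hard to verify. Eckhardt \cite{Eck} points out that the CCAP was not known even for reduced free products of nuclear $\Cstar$-algebras, and shows that state-preserving finite-rank u.c.p.\ approximations need not exist on $M_2\otimes C[0,1]$. Second, the results concern only the constant $1$. Whether a free product of two weakly amenable groups is weakly amenable is recorded as an open problem in \cite[Question 6.15]{VerSurvey} and in \cite{DG}. Vergara \cite{Ver} settled the case of an amenable and a hyperbolic group.

We address both points. Write $\Cliq(\Gamma)$ for the set of finite cliques of $\Gamma$.

\begin{thmx}\label{thm:A}
Let $\Gamma$ be a simple graph. For $v\in V\Gamma$ let $A_v$ be a unital $\Cstar$-algebra with a GNS-faithful state $\varphi_v$, and put $M_v=\pi_{\varphi_v}(A_v)''$. The reduced graph product $\calA=*_{v,\Gamma}(A_v,\varphi_v)$ satisfies
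\[
\Lambda(\calA)\leq \sup_{\Gamma_0\in\Cliq(\Gamma)}\ \prod_{v\in\Gamma_0}\max\{\Lambda(A_v),\Lambda_*(M_v)\}.
\]
In particular, $\calA$ has the CCAP if every $A_v$ has the CCAP and every $M_v$ has the wk-$*$ CCAP, for instance if every $A_v$ is nuclear.
\end{thmx}

The hypothesis in the last sentence is strictly weaker than the existence of a u.c.p.\ extension for the CCAP (Remark \ref{rem:Borst} and Example \ref{ex:strict}). For von Neumann algebras and groups we get an exact formula.

\begin{thmx}\label{thm:B}
Let $\Gamma$ be a simple graph, and let $\calM$ be the graph product of von Neumann algebras $M_v$ with respect to normal GNS-faithful states. Then
\[
\Lambda_*(\calM)=\sup_{\Gamma_0\in\Cliq(\Gamma)}\ \prod_{v\in\Gamma_0}\Lambda_*(M_v).
\]
The same formula holds for graph products of discrete groups. In particular, $\Lambda(G*H)=\max\{\Lambda(G),\Lambda(H)\}$ for all discrete groups $G$ and $H$.
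\end{thmx}

The third result explains why von Neumann algebras appear in Theorem \ref{thm:A}.

\begin{thmx}\label{thm:C}
Let $A$ be a unital $\Cstar$-algebra with a GNS-faithful state $\varphi$, and let $\tau$ be the Haar state on $C(\TT)$. Then
\[
\Lambda\big((A,\varphi)*(C(\TT),\tau)\big)=\max\{\Lambda(A),\Lambda_*(\pi_\varphi(A)'')\}.
\]
\end{thmx}

So the pairs $(A,\varphi)$ with $\Lambda(A)=\Lambda_*(\pi_\varphi(A)'')=1$ form the largest class that contains $(C(\TT),\tau)$ and all of whose graph products have the CCAP. Ricard and Xu \cite{RX} ask whether reduced free products preserve the CCAP with no further hypothesis. By Theorems \ref{thm:A} and \ref{thm:C}, this holds if and only if the CCAP of $A$ always implies the wk-$*$ CCAP of $\pi_\varphi(A)''$. We do not decide this last question, in which free products no longer occur.

As in \cite{BP,RX,Borst}, our approximating maps are graph products of maps on the vertex algebras, composed with a truncated Poisson semigroup. The difference is in the norm estimate. Instead of working on words of fixed length and comparing with a u.c.p.\ map, we bound the graph product map on the whole algebra at once. In Section \ref{sec:admissible} we introduce \emph{$C$-admissible} maps, and show that in a graph product of such maps the constants multiply only along cliques. In Section \ref{sec:approx} we show that the identity of a von Neumann algebra $M$ is a limit of state-preserving $C$-admissible maps of finite rank, for every $C>\Lambda_*(M)$. Theorem \ref{thm:B} follows in Section \ref{sec:vN}. In Section \ref{sec:Cstar} we prove Theorem \ref{thm:A} by passing through the biduals of the vertex algebras, and in Section \ref{sec:necessity} we prove Theorem \ref{thm:C}.

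\section{Preliminaries}

All $\Cstar$-algebras and representations are unital, and finite-rank maps are understood to be bounded. We write $p^\perp=1-p$ for a projection $p$, and $\omega_\xi=\langle\,\cdot\,\xi,\xi\rangle$ for a vector $\xi$. General references are \cite{BO,Paulsen,Sakai}.

\subsection*{Cowling--Haagerup constants}
The constant $\Lambda(A)\in[1,\infty]$ is the infimum of the numbers $C$ such that $\Id_A$ is a point-norm limit of finite-rank maps of cb-norm at most $C$. The constant $\Lambda_*(M)$ is defined in the same way, with normal maps and the point-$\sigma$-weak topology. We use the following known facts.

\begin{enumerate}[(F1)]
\item A completely bounded map $T:A\to B(\calK)$ can be written as $V^*\pi(\cdot)W$ with $\pi$ a representation and $\|V\|^2,\|W\|^2\leq\|T\|_{cb}$. If $T$ is normal, then $\pi$ can be chosen normal. Maps into $B(\calK)$ extend to larger $\Cstar$-algebras with the same cb-norm, and u.c.p.\ maps on operator systems extend to u.c.p.\ maps.
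\item For a convex set of maps into a $\Cstar$-algebra, the point-weak and point-norm closures agree. For a convex set of maps into a von Neumann algebra, the point-$\sigma$-weak and point-$\sigma$-strong closures agree.
\item $\Lambda_*(M\mathbin{\overline{\otimes}}N)=\Lambda_*(M)\Lambda_*(N)$, by Sinclair and Smith \cite{SS}.
\item The constant $\Lambda_*$ equals $1$ for direct sums of type I factors. It does not increase when passing to a corner or to the range of a normal conditional expectation. If $s\in M$ is a projection with central support $1$, then $\Lambda_*(M)=\Lambda_*(sMs)$, because $M$ is a corner of $sMs\mathbin{\overline{\otimes}}B(\calE)$ for some Hilbert space $\calE$.
\item If $\Lambda(A)<\infty$, then $A$ is exact and hence, by Kirchberg's theorem, locally reflexive \cite[Chapters 9 and 12]{BO}. This means that the inclusion of any finite-dimensional operator system $E\subseteq A^{**}$ is a point-$\sigma$-weak limit of u.c.p.\ maps $E\to A$.
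\item If $\varphi\leq\psi$ are normal positive functionals on $M$, then $\varphi=\psi(a\,\cdot\,a)$ for some $a\in M$ with $0\leq a\leq 1$ (Sakai's Radon--Nikodym theorem \cite[Section 1.24]{Sakai}).
\end{enumerate}

\begin{lemma}\label{lem:L2}
Let $M\subseteq B(\calH)$ have a cyclic unit vector $\xi$, and let $A\subseteq M$ be a $\sigma$-weakly dense $*$-subalgebra. Let $(\Psi_i)$ be a net of normal finite-rank maps on $M$ with $\|\Psi_i\|_{cb}\leq C$. Suppose that $\|\Psi_i(x)\xi\|\leq c\|x\xi\|$ for a constant $c$ and all $x\in M$, and that $\Psi_i(a)\xi\to a\xi$ for all $a\in A$. Then $\Lambda_*(M)\leq C$.
\end{lemma}
\begin{proof}
As $A\xi$ is dense, $\Psi_i(x)\xi\to x\xi$ for all $x\in M$. Let $s\in M$ be the support of $\omega_\xi$. The vector $\xi$ is separating for $sMs$, so $s\Psi_i(x)s\to x$ strongly for $x\in sMs$. The central support of $s$ is $1$ because $\xi$ is cyclic. Now apply (F4).
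\end{proof}

\subsection*{Words}
Let $\calW$ be the right-angled Coxeter group generated by involutions $v\in V\Gamma$, in which adjacent vertices commute. Any two reduced expressions of $\ww\in\calW$ differ by a sequence of swaps of consecutive commuting letters. We say that $\ww$ \emph{starts} (\emph{ends}) with $v$ if one of its reduced expressions does.

Given a reduced expression $\ww=w_1\cdots w_n$, we order the positions $1,\ldots,n$ by the transitive relation $\prec$ generated by
\[
i\prec j\quad\text{if $i<j$ and the vertices $w_i,w_j$ are equal or non-adjacent}.
\]
The resulting poset $[\ww]$, in which $i$ carries the label $w_i$, does not depend on the expression. Its linear extensions are the reduced expressions of $\ww$. We note two consequences.
\begin{enumerate}[(W1)]
\item The labels of an antichain in $[\ww]$ are distinct and form a clique.
\item The concatenation of reduced expressions of $\uu$ and $\ww$ is reduced, unless $\uu$ ends with a letter with which $\ww$ starts.
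\end{enumerate}

\subsection*{Graph products of operator algebras}
Let $\calH=(\calH_v,\xi_v)_{v\in V\Gamma}$ be a family of Hilbert spaces with unit vectors. Put
\[
\oH_v=\calH_v\ominus\CC\xi_v,\qquad \oH_{\ww}=\bigotimes_{i\in[\ww]}\oH_{w_i},\qquad \calF(\calH)=\bigoplus_{\ww\in\calW}\oH_{\ww},
\]
where the empty word contributes $\CC\Omega$. Let $\calF_0(\calH)$ be the algebraic direct sum of the Hilbert spaces $\oH_{\ww}$. If $\ww$ does not start with $v$, we identify $\calH_v\otimes\oH_{\ww}$ with $\oH_{\ww}\oplus\oH_{v\ww}$. This gives
\begin{equation}\label{eq:split}
\calF(\calH)=\calH_v\otimes\bigoplus_{v\ww\text{ reduced}}\oH_{\ww},
\end{equation}
and we set $\lambda_v(a)=a\otimes1$ for $a\in B(\calH_v)$. These operators preserve $\calF_0(\calH)$, and the ranges of $\lambda_u$ and $\lambda_v$ commute when $u$ and $v$ are adjacent. We usually omit $\lambda_v$ from the notation.

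Let $A_v\subseteq B(\calH_v)$ be $\Cstar$-algebras and put $\varphi_v=\omega_{\xi_v}|_{A_v}$. Their \emph{graph product} $\calA$ is the $\Cstar$-algebra generated by the $\lambda_v(A_v)$. If the $A_v$ are von Neumann algebras, their von Neumann algebraic graph product is $\calA''$. The \emph{reduced} graph product of \cite{CF} is the case where each $\calH_v$ is the GNS space of $\varphi_v$. We will also need non-cyclic vectors $\xi_v$. A \emph{reduced operator} of length $n$ is a product $a_1\cdots a_n$ with $a_k\in\ker\varphi_{v_k}$ and $v_1\cdots v_n$ reduced. We count $1$ as a reduced operator of length $0$. The reduced operators span a dense $*$-subalgebra of $\calA$.

Let $\calL=(\calL_v,\zeta_v)_v$ be a second family. An operator $X_v:\calH_v\to\calL_v$ is \emph{pointed} if $X_v\xi_v=\zeta_v$ and $X_v^*\zeta_v=\xi_v$. A family $X$ of pointed operators defines a map $\calF(X):\calF_0(\calH)\to\calF_0(\calL)$, equal to $\bigotimes_iX_{w_i}$ on $\oH_{\ww}$. It may be unbounded. With respect to \eqref{eq:split} we have $\calF(X)=X_v\otimes\calF(X)$, and so
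\begin{equation}\label{eq:defect}
\lambda_v(b)\calF(X)-\calF(X)\lambda_v(a)=(bX_v-X_va)\otimes\calF(X)
\end{equation}
for $a\in B(\calH_v)$ and $b\in B(\calL_v)$.

The next lemma is of the type proved for free products by Blanchard and Dykema \cite{BD}; see also \cite[Section 4]{Borst}. We include a proof that covers non-cyclic vectors and normality.

\begin{lemma}\label{lem:rep}
Let $\pi_v:A_v\to B(\calL_v)$ be representations with $\omega_{\zeta_v}\circ\pi_v=\varphi_v$. There is a representation $\pi:\calA\to B(\calF(\calL))$ with $\pi(\lambda_v(a))=\lambda_v(\pi_v(a))$. If the $A_v$ are von Neumann algebras and the $\pi_v$ are normal, then $\pi$ extends normally to $\calA''$.
\end{lemma}
\begin{proof}
1) Suppose first that $\calL_v=\calH_v\oplus(\calH_v\otimes\calE_v)$, that $\zeta_v=\xi_v\oplus0$, and that $\pi_v$ is the amplification $\alpha_v(a)=a\oplus(a\otimes1)$. We show that $\calA''$ has a normal representation $\alpha$ of the required form.

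Assume that $\calE_v\neq0$ for only one vertex $v$. Let $\calU$ be the set of $\uu$ for which $\uu v$ is reduced, so that $\calF(\calH)=\bigoplus_{\uu\in\calU}\oH_{\uu}\otimes\calH_v$. Let $\calT$ be the set of $\tbold$ for which $v\tbold$ is reduced and starts with no letter other than $v$. By (W2), $\uu v\tbold$ is reduced for $\uu\in\calU$ and $\tbold\in\calT$. The positions labelled $v$ in a word are totally ordered. Split each tensor at the least position whose leg lies in $\calH_v\otimes\calE_v$, if there is one, and let $\tbold$ consist of the positions above it. We obtain
\[
\calF(\calL)=\calF(\calH)\oplus\bigoplus_{\tbold\in\calT}\bigoplus_{\uu\in\calU}\oH_{\uu}\otimes(\calH_v\otimes\calE_v)\otimes\oL_{\tbold}
=\calF(\calH)\otimes\Big(\CC\oplus\bigoplus_{\tbold\in\calT}\calE_v\otimes\oL_{\tbold}\Big).
\]
Let $y\in V\Gamma$ and $a\in B(\calH_y)$. We claim that $\lambda_y(\alpha_y(a))=\lambda_y(a)\otimes1$ in this decomposition. The set $\calU$ is partitioned into pairs $\{\uu,y\uu\}$ with $y\uu v$ reduced and, if $y=v$, singletons $\{\uu\}$ with all letters of $\uu$ adjacent to $v$. For fixed $\tbold$, the two summands of a pair add up to $\calH_y\otimes\oH_{\uu}\otimes(\calH_v\otimes\calE_v)\otimes\oL_{\tbold}$, and both operators act by $a$ on the first leg. On the summand of a singleton, both act by $a$ on the leg $\calH_v$. This proves the claim.

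Iterating, we get $\alpha$ when finitely many $\calE_v$ are non-zero. In general $\calF(\calL)$ is the closure of an increasing union of reducing subspaces of this kind, so $\alpha$ exists and is normal.

2) In the general case write $\calL_v=\overline{\pi_v(A_v)\zeta_v}\oplus\calL_v'$. The first summand embeds equivariantly in $\calH_v$, with $\zeta_v\mapsto\xi_v$. The representation on $\calL'_v$ extends to a u.c.p.\ map on $B(\calH_v)$, which is a point-weak limit of normal u.c.p.\ maps. Hence, for $\calE_v$ large enough, there is a net of pointed isometries $Z_{v,i}:\calL_v\to\calH_v\oplus(\calH_v\otimes\calE_v)$ with $Z_{v,i}^*\alpha_v(a)Z_{v,i}\to\pi_v(a)$ weakly for all $a\in A_v$. Expanding the square of the norm and using that $\pi_v$ is multiplicative, we see that $\alpha_v(a)Z_{v,i}-Z_{v,i}\pi_v(a)\to0$ strongly.

Pass to the product net. The maps $\calF(Z_i)$ are isometries, and by \eqref{eq:defect} they asymptotically intertwine $\lambda_v(\pi_v(a))$ with $\alpha(\lambda_v(a))$ in the strong topology. The same then holds for polynomials in these operators. So $\pi(x)=\lim_i\calF(Z_i)^*\alpha(x)\calF(Z_i)$ defines the required representation. If the $\pi_v$ are normal, we can take for $Z_v$ exact intertwiners, and then $\pi=\calF(Z)^*\alpha(\cdot)\calF(Z)$ is normal.
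\end{proof}

\section{Graph products of admissible maps}\label{sec:admissible}

In this section we define a class of completely bounded maps that contains the u.c.p.\ maps. The main result is the norm estimate for their graph products in Theorem \ref{thm:product}.

\subsection{Admissible maps}

\begin{definition}\label{def:adm}
Let $\calK$ be a Hilbert space with a unit vector $\eta$, and let $C\geq1$. A unital map $T:A\to B(\calK)$ is \emph{$C$-admissible} if there are a representation $\pi:A\to B(\calL)$, a projection $P\in\pi(A)'$, a unit vector $\zeta\in P\calL$ and operators $V,W:\calK\to\calL$ such that
\[
T=V^*\pi(\cdot)W,\qquad V\eta=W\eta=\zeta,
\]
and
\begin{equation}\label{eq:weight}
X^*(P+C^{-1}P^\perp)X\leq1\qquad\text{for } X\in\{V,W\}.
\end{equation}
We call the left-hand side of \eqref{eq:weight} the \emph{weight} of $X$. If $A$ is a von Neumann algebra and $\pi$ can be chosen normal, we call $T$ \emph{normally $C$-admissible}.
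\end{definition}

\begin{lemma}\label{lem:adm}
Let $T:A\to B(\calK)$ be $C$-admissible, with data as above.
\begin{enumerate}[(i)]
\item $V$ and $W$ are pointed, $\|T\|_{cb}\leq C$, and $\psi:=\omega_\eta\circ T$ equals the state $\omega_\zeta\circ\pi$. Moreover $\|T(a)\eta\|^2\leq\psi(a^*a)$.
\item The $C$-admissible maps form a convex set containing the u.c.p.\ maps.
\item If $T':A\to B(\calK')$ is unital with $\|T'\|_{cb}\leq C$, then $T\oplus T'$ is $C$-admissible for the vector $\eta\oplus0$.
\item If $\Theta:A'\to A$ is u.c.p., then $T\circ\Theta$ is $C$-admissible.
\end{enumerate}
For normal maps, (ii)--(iv) also hold with ``normally $C$-admissible''.
\end{lemma}
\begin{proof}
(i) The contraction $(P+C^{-1/2}P^\perp)X$ maps $\eta$ to the unit vector $\zeta$. Its adjoint therefore maps $\zeta$ to $\eta$, that is, $X^*\zeta=\eta$. Also $\|X\|^2\leq C$ and $\|PX\|\leq1$. The last assertion follows from $T(a)\eta=V^*P\pi(a)\zeta$.

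(ii) For $tT_1+(1-t)T_2$ take the direct sum of the data, with $V,W,\zeta$ scaled by $\sqrt t$ and $\sqrt{1-t}$. For a u.c.p.\ map take a Stinespring dilation and $P=1$.

(iii) Add a factorization of $T'$ from (F1), with $P=0$ on the new summand.

(iv) Let $\pi\circ\Theta=Z^*\pi'(\cdot)Z$ be a Stinespring dilation, and let $P'$ be the projection onto the closed span of $\pi'(A')ZP\calL$. The operator $Z^*\pi'(a)ZP=\pi(\Theta(a))P$ has range in $P\calL$. So $P^\perp Z^*P'=0$, and hence $Z^*P'Z\leq P$. It follows that $Z^*(P'+C^{-1}P'^\perp)Z\leq P+C^{-1}P^\perp$, and we can use $\pi',P',Z\zeta,ZV,ZW$.
\end{proof}

\subsection{The norm of the graph product map}
For u.c.p.\ maps the following theorem is known, see \cite{BD,CF,Borst}. Step 1 of the proof is the computation from that case.

\begin{theorem}\label{thm:product}
Let $\calA$ be the graph product of $\Cstar$-algebras $A_v\subseteq B(\calH_v)$, and let $\calK=(\calK_v,\eta_v)_v$ be a family of Hilbert spaces with unit vectors. Let $T_v:A_v\to B(\calK_v)$ be $C_v$-admissible with $\omega_{\eta_v}\circ T_v=\varphi_v$, and suppose that
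\[
C_\Gamma:=\sup_{\Gamma_0\in\Cliq(\Gamma)}\prod_{v\in\Gamma_0}C_v<\infty.
\]
Then there is a unital map $T=*_{v,\Gamma}T_v:\calA\to B(\calF(\calK))$ with $\|T\|_{cb}\leq C_\Gamma$ and
\[
T(a_1\cdots a_n)=T_{v_1}(a_1)\cdots T_{v_n}(a_n)
\]
for all reduced operators. If the $A_v$ are von Neumann algebras and the $T_v$ are normally $C_v$-admissible, then $T$ extends to a normal map on $\calA''$ with the same bound.
\end{theorem}

\begin{proof}
Choose data $\pi_v,\calL_v,P_v,\zeta_v,V_v,W_v$ for $T_v$. As $T_v$ is unital, $V_v^*W_v=1$. Let $\pi$ be the representation on $\calF(\calL)$ from Lemma \ref{lem:rep}. We first factor $T$ using the unbounded maps $\calF(V)$ and $\calF(W)$. We then make these maps bounded by changing them on tensor legs that $\pi(\calA)$ cannot reach.

\medskip
1) We show that on $\calF_0(\calK)$, for every reduced operator,
\begin{equation}\label{eq:formal}
\calF(V^*)\pi(a_1\cdots a_n)\calF(W)=T_{v_1}(a_1)\cdots T_{v_n}(a_n).
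\end{equation}
Let $q_v$ be the projection onto $\ker V_v^*\subseteq\oL_v$, and put $\calN_v=\lambda_v(q_v)\calF_0(\calL)$. For $a\in A_v$ we have $V_v^*(\pi_v(a)W_v-W_vT_v(a))=0$. By \eqref{eq:defect}, the operator
\[
D(a)=\pi(a)\calF(W)-\calF(W)T_v(a)
\]
therefore takes values in $\calN_v$. Since $\calF(V^*)\calF(W)=1$, the difference of the two sides of \eqref{eq:formal} is
\[
\sum_{k=1}^n\calF(V^*)\pi(a_1\cdots a_{k-1})D(a_k)T_{v_{k+1}}(a_{k+1})\cdots T_{v_n}(a_n).
\]
So it suffices to show that $\calF(V^*)\pi(a_1\cdots a_{k-1})$ vanishes on $\calN_{v_k}$.

Reorder $a_1,\ldots,a_{k-1}$ so that the positions $i\prec k$ come first. The other factors belong to vertices adjacent to $v_k$. They commute with $\lambda_{v_k}(q_{v_k})$ and so preserve $\calN_{v_k}$. We may thus delete them and assume that $v_1\cdots v_k$ ends with no letter other than $v_k$. The space $\calN_{v_k}$ is spanned by vectors $y\in\ker V_{v_k}^*\otimes\oL_{\ww}$ with $v_k\ww$ reduced. For such $\ww$ the word $v_1\cdots v_k\ww$ is reduced by (W2). As $\pi_{v_i}(a_i)\zeta_{v_i}\perp\zeta_{v_i}$, we get
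\[
\pi(a_1\cdots a_{k-1})y=\pi_{v_1}(a_1)\zeta_{v_1}\otimes\cdots\otimes\pi_{v_{k-1}}(a_{k-1})\zeta_{v_{k-1}}\otimes y .
\]
This vector is annihilated by $\calF(V^*)$, which proves \eqref{eq:formal}.

\medskip
2) We construct operators that commute with $\pi$. Let $J\subseteq[\ww]$ be an antichain, possibly empty. Put
\[
J^+=\{j\in[\ww]: i\prec j\text{ for some }i\in J\},\qquad J^-=[\ww]\setminus(J\cup J^+).
\]
Let $X,Y,Z$ be families, indexed by $V\Gamma$, of operators between the orthogonal complements of the distinguished vectors. We write $[X,Y,Z]_J$ for the tensor product over $i\in[\ww]$ whose $i$-th factor is $X_{w_i}$ for $i\in J^-$, is $Y_{w_i}$ for $i\in J$, and is $Z_{w_i}$ for $i\in J^+$. In this notation $P_v,V_v,W_v$ stand for their restrictions to $\oL_v$ or $\oK_v$. For every family $X$ of operators on the legs we have
\begin{equation}\label{eq:partition}
\sum_{J}\,[X,1-X,1]_J=1,
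\end{equation}
the sum being over all antichains of $[\ww]$. To see this, expand $\bigotimes_i(X_{w_i}+(1-X_{w_i}))$ as a sum over the set $I$ of positions where $1-X_{w_i}$ is chosen. The sets $I$ whose set of minimal elements is $J$ are exactly those with $J\subseteq I\subseteq J\cup J^+$, and their terms add up to $[X,1-X,1]_J$.

By \eqref{eq:partition}, the projections $Q_J=[P,P^\perp,1]_J$ on $\oL_{\ww}$ have sum $1$, so they are mutually orthogonal. For a family $Z_v\in B(\oL_v)$ define $h(Z)$ on $\calF_0(\calL)$ by
\[
h(Z)|_{\oL_{\ww}}=\sum_J\,[P,P^\perp,Z]_J .
\]
The $J$-th term acts within the range of $Q_J$, and so $h(Z)^*h(Z')=h(Z^*Z')$.

We claim that $h(Z)$ commutes with $\pi(a)$ for $a\in A_v$. Let $v\ww$ be reduced. The poset $[v\ww]$ is $[\ww]$ with one additional minimal position $0$. The antichains $J$ of $[v\ww]$ that avoid $0$ are the antichains of $[\ww]$. For these, $J^+$ is the same in both posets and $0\in J^-$. The terms of the antichains containing $0$ have $P_v^\perp$ as their first factor. Hence on $\calL_v\otimes\oL_{\ww}=\oL_{\ww}\oplus\oL_{v\ww}$ we have
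\[
h(Z)=P_v\otimes h(Z)|_{\oL_{\ww}}+P_v^\perp\otimes Y
\]
for some $Y\in B(\oL_{\ww})$. This commutes with $\pi_v(a)\otimes1$, because $P_v\in\pi_v(A_v)'$.

\medskip
3) As $W_v$ is bounded below, there is an isometry $I_v:\oK_v\to\oL_v$. Define
\[
\widetilde W=h(IV^*)\calF(W),\qquad\widetilde V=h(IW^*)\calF(V).
\]
We have $h(IW^*)^*h(IV^*)=h(WV^*)$. Since $W_vV_v^*W_v=W_v$, we also have $h(WV^*)\calF(W)=\sum_JQ_J\calF(W)=\calF(W)$ on each $\oK_{\ww}$. So Step 2 gives, for a reduced operator $x$ and $\beta,\beta'\in\calF_0(\calK)$,
\begin{equation}\label{eq:same}
\begin{split}
\langle\pi(x)\widetilde W\beta,\widetilde V\beta'\rangle&=\langle\pi(x)h(WV^*)\calF(W)\beta,\calF(V)\beta'\rangle\\
&=\langle\pi(x)\calF(W)\beta,\calF(V)\beta'\rangle .
\end{split}
\end{equation}
The map $\widetilde W$ sends $\oK_{\ww}$ to $\oL_{\ww}$ and equals $\sum_J[PW,P^\perp W,I]_J$ there. The terms of this sum have orthogonal ranges. Condition \eqref{eq:weight} says that $W_v^*P_v^\perp W_v\leq C_v(1-W_v^*P_vW_v)$. Using (W1) and \eqref{eq:partition}, we find on $\oK_{\ww}$
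\[
\widetilde W^*\widetilde W=\sum_J\,[W^*PW,W^*P^\perp W,1]_J\leq C_\Gamma\sum_J\,[W^*PW,1-W^*PW,1]_J=C_\Gamma .
\]
Thus $\|\widetilde W\|^2\leq C_\Gamma$, and likewise $\|\widetilde V\|^2\leq C_\Gamma$. By \eqref{eq:formal} and \eqref{eq:same}, the map $T=\widetilde V^*\pi(\cdot)\widetilde W$ has the required properties. It is normal when $\pi$ is.
\end{proof}

\subsection{Truncating the word length}
The next statement is essentially contained in \cite[Sections 3 and 4]{Borst}. It also follows quickly from Theorem \ref{thm:product}, by the analyticity argument that is standard for groups acting on trees (compare \cite{Oz}).

\begin{corollary}\label{cor:truncate}
Let $S\subseteq V\Gamma$ be finite, let $0\leq r<1$ and let $n\geq0$. There is a completely bounded map $\Phi_{S,r,n}$ on $\calA$ that multiplies a reduced operator of length $d$ by $r^d$ if $d\leq n$ and all its letters lie in $S$, and annihilates it otherwise. We have $\lim_n\|\Phi_{S,r,n}\|_{cb}=1$. For von Neumann algebras the same holds on $\calA''$, with normal maps.
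\end{corollary}
\begin{proof}
Fix $v$, and let $e$ be the projection onto $\CC\xi_v$. For $|z|<1$ put $D_z=e+ze^\perp$ and
\[
R_{v,z}(a)=za+(1-z)\varphi_v(a)1=D_zaD_z+e^\perp\big((z-z^2)a+(1-z)\varphi_v(a)1\big)e^\perp .
\]
The map in parentheses has cb-norm at most $|1-z|(1+|z|)$. Factor it by (F1), and take $P=1$ for the first term and $P=0$ for the second. Both weights are then at most $e+(|z|^2+C^{-1}|1-z|(1+|z|))e^\perp$. So $R_{v,z}$ is $C(z)$-admissible with $C(z)=|1-z|/(1-|z|)$.

Let $\Phi_z$ be the graph product of the maps $R_{v,z}$ for $v\in S$ and $R_{v,0}$ for $v\notin S$. Then $\|\Phi_z\|_{cb}\leq C(z)^{|S|}$, and $\Phi_z(x)$ is a polynomial in $z$ for $x$ in the span of the reduced operators. Thus $z\mapsto\Phi_z$ is a locally bounded function into the Banach space of (normal) completely bounded maps, and it is analytic when tested against a norming set of functionals. In the normal case we use Kaplansky's density theorem here. It is therefore analytic, and its Taylor series $\sum_dz^d\calP_d$ converges in cb-norm. Put $\Phi_{S,r,n}=\sum_{d\leq n}r^d\calP_d$, and note that $C(r)=1$.
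\end{proof}

For free products Theorem \ref{thm:product} gives $\|\Phi_z\|_{cb}\leq|1-z|/(1-|z|)$, in agreement with the bound of Haagerup and M\"oller \cite{HM}.

\section{Admissible approximations of the identity}\label{sec:approx}

In this section we fix a von Neumann algebra $M\subseteq B(\calH)$, a unit vector $\xi\in\calH$ and a constant $C>\Lambda_*(M)$. In particular $C>1$. We put $\varphi=\omega_\xi|_M$, and we write $s\in M$ for the support of $\varphi$ and $e$ for the projection onto $\CC\xi$. Our aim is Theorem \ref{thm:approx}. The first lemma is the averaging estimate familiar from quasicentral approximate units \cite{Arv}.

\begin{lemma}\label{lem:average}
Let $p_1\leq\cdots\leq p_{N+1}$ be projections on a Hilbert space. Let $y_1,\ldots,y_N$ be operators of norm at most $c$ with $p_{k+1}^\perp y_kp_k=0=p_ky_kp_{k+1}^\perp$. Then
\[
\Big\|\frac1N\sum_{k=1}^N\big(y_k-p_ky_kp_k-p_k^\perp y_kp_k^\perp\big)\Big\|\leq\frac{2c}{\sqrt N}.
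\]
\end{lemma}
\begin{proof}
With $d_k=p_{k+1}-p_k$, the $k$-th term is $d_ky_kp_k+p_ky_kd_k$. The $d_k$ are mutually orthogonal, so $\sum_kd_ky_kp_k$ and $\sum_kp_ky_kd_k$ have norm at most $c\sqrt N$.
\end{proof}

\begin{lemma}\label{lem:normalize}
Let $\calC$ be the set of unital normal finite-rank maps $T:M\to M$ with $\|T\|_{cb}\leq C$ such that $T(sx)=sT(x)$ and $T(xs)=T(x)s$ for all $x$. For every finite-rank projection $p\in B(\calH)$ we have $\inf_{T\in\calC}\|p(T-\Id)(\cdot)p\|_{cb}=0$.
\end{lemma}
\begin{proof}
Choose $\Lambda_*(M)<C_0<C$ and normal finite-rank maps $T_i\to\Id$ with $\|T_i\|_{cb}\leq C_0$. By (F2) we may assume that the convergence is point-$\sigma$-strong. Replacing $T_i$ by the average of the maps $x\mapsto uT_i(uxu')u'$ over $u,u'\in\{1,2s-1\}$, we may also assume that $T_i$ commutes with left and right multiplication by $s$.

Let $q_i$ be the spectral projection of $|1-T_i(1)|$ for the interval $[0,C-C_0]$. It commutes with $s$, and $q_i\to1$ strongly. Let $E$ be a normal conditional expectation of $M$ onto $\CC s+\CC s^\perp$, and put
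\[
T_i'(x)=\big(q_iT_i(x)q_i+E(x)q_i^\perp\big)+E(x)q_i(1-T_i(1))q_i .
\]
The first term has cb-norm at most $C_0$, and the second at most $C-C_0$. So $T_i'\in\calC$, and $T_i'\to\Id$ point-$\sigma$-strongly. In particular $\omega\circ T_i'\to\omega$ weakly in $M_*$ for every $\omega\in M_*$. The set $\calC$ is convex, so by Mazur's theorem we can make $\|\omega\circ T-\omega\|$ small for finitely many $\omega$ at once, with $T\in\calC$. Apply this to the matrix coefficients of $x\mapsto pxp$.
\end{proof}

\begin{theorem}\label{thm:approx}
There is a net of normally $C$-admissible finite-rank maps $T_i:M\to M$ such that $\varphi\circ T_i=\varphi$ and $T_i(x)\to x$ $\sigma$-strongly for all $x\in M$.
\end{theorem}

\begin{proof}
All maps and representations in this proof are normal. Fix a finite-rank projection $p\geq e$ and $\eps>0$.

\medskip
1) We find $T\in\calC$ close to an admissible map into $B(\calH)$. Take $N$ with $2C/\sqrt N\leq\eps/2$, and put $p_1=p$. Given $p_k$, use Lemma \ref{lem:normalize} to choose $T_k\in\calC$ with $\|p_k(T_k-\Id)(\cdot)p_k\|_{cb}\leq\eps/2$. Then choose a finite-rank projection $p_{k+1}\geq p_k$ whose range contains $T_k(M)p_k\calH$ and $T_k(M)^*p_k\calH$. Define
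\[
T=\frac1N\sum_{k=1}^NT_k,\qquad U(x)=\frac1N\sum_{k=1}^N\big(p_kxp_k+p_k^\perp T_k(x)p_k^\perp\big).
\]
By Lemma \ref{lem:adm}(ii) and (iii), $U:M\to B(\calH)$ is $C$-admissible. It satisfies $pU(x)p=pxp$, and so $\omega_\xi\circ U=\varphi$. Put $\Delta=T-U$. Lemma \ref{lem:average}, applied to matrices over $M$, gives $\|\Delta\|_{cb}\leq\eps$. Since $T\in\calC$, $se=e$ and $p_k^\perp e=0$, we also have
\begin{equation}\label{eq:Delta}
\Delta(1)=0,\qquad\Delta(xs)e=\Delta(x)e,\qquad e\Delta(sx)=e\Delta(x).
\end{equation}

\medskip
2) We make $T$ admissible by a small perturbation of rank one. By (F1), write $\Delta=V_1^*\pi_1(\cdot)W_1$ with $\|V_1\|^2,\|W_1\|^2\leq\eps$. Put
\[
V_0=\pi_1(s)V_1e,\qquad W_0=\pi_1(s)W_1e,\qquad\chi=(\omega_{V_0\xi}+\omega_{W_0\xi})\circ\pi_1,\qquad g=\chi-\omega_\xi\circ\Delta .
\]
Then $\chi$ is positive, $\chi=\chi(s\,\cdot\,s)$, $g(1)=\chi(1)\leq2\eps$ and $\|g\|\leq3\eps$. Consider the columns
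\[
V_2=\begin{pmatrix}V_1e^\perp\\V_1e^\perp+W_0\\V_0\end{pmatrix},\qquad
W_2=\begin{pmatrix}W_1e^\perp\\W_0\\W_1e^\perp+V_0\end{pmatrix}.
\]
They satisfy $V_2\xi=W_2\xi$ and $\|V_2\|^2,\|W_2\|^2\leq4\eps$. By \eqref{eq:Delta},
\begin{align*}
V_2^*\pi_1^{\oplus3}(x)W_2&=e^\perp\Delta(x)e^\perp+e^\perp\Delta(x)e+e\Delta(x)e^\perp+\chi(x)e\\
&=\Delta(x)+g(x)e .
\end{align*}
By (F1), the map $x\mapsto g(x)e^\perp$ has a factorization whose two operators vanish on $\xi$ and have squared norm at most $3\eps$. Taking the direct sum, we obtain
\[
\Delta+g(\cdot)1=V_3^*\pi_3(\cdot)W_3,\qquad V_3\xi=W_3\xi,\qquad\|V_3\|^2,\|W_3\|^2\leq7\eps .
\]
Here $V_3^*W_3=\chi(1)1$. For $X\in\{V_3,W_3\}$ it follows that $X^*X\xi=\chi(1)\xi$, and so
\[
X^*X\leq\chi(1)e+7\eps e^\perp .
\]
For this factorization we take $P=1$, so that the weight of $X$ is $X^*X$.

Put $t=7\eps C/(C-1)$ and $m=1+\chi(1)+t$. Factor $t\varphi(\cdot)1$ through the representation $x\mapsto x\otimes1$ on $\calH\otimes\calH$, with both operators equal to $\beta\mapsto\sqrt t\,\xi\otimes\beta$ and with $P=1\otimes e$. The weight is $t(e+C^{-1}e^\perp)$. Now take the direct sum of the factorizations of $U$, of $\Delta+g(\cdot)1$ and of $t\varphi(\cdot)1$. Its two operators map $\xi$ to the same vector, which lies in the range of $P$ and has squared norm $m$. As $7\eps+t/C=t$, both weights are at most
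\[
1+(\chi(1)+t)e+te^\perp\leq m .
\]
Hence the unital finite-rank map
\[
T'=m^{-1}\big(T+(g+t\varphi)(\cdot)1\big):M\to M
\]
is $C$-admissible. As $\eps\to0$ we have $m\to1$ and $\|T'-U\|_{cb}\to0$.

\medskip
3) We restore the state, by a correction of the kind used for completely positive maps in \cite{Haa85}. The state $\psi=\varphi\circ T'$ satisfies $m\psi=(1+t)\varphi+\chi$. So $\varphi\leq m\psi$ and $\psi=\psi(s\,\cdot\,s)$. Apply (F6) in $sMs$ and add $s^\perp$ to the resulting element. This gives $a\in M$ with $0\leq a\leq1$, $1-a\in sMs$ and $\varphi=m\psi(a\,\cdot\,a)$ on $M$. The map
\[
\Theta(x)=axa+\varphi(x)(1-a^2)
\]
is u.c.p., and $\psi\circ\Theta=m^{-1}\varphi+(1-m^{-1})\varphi=\varphi$. So $T''=T'\circ\Theta$ has finite rank and preserves $\varphi$. It is $C$-admissible by Lemma \ref{lem:adm}(iv).

We have $\varphi((1-a)^2)\leq m\psi(1-a^2)=m-1$, and $\varphi$ is faithful on $sMs$. Hence $a\to1$ strongly as $\eps\to0$. For each $x\in M$ it follows that
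\[
p(T''(x)-x)p=p\,(T'-U)(\Theta(x))\,p+p(\Theta(x)-x)p\longrightarrow0 .
\]
The projection $p$ was arbitrary and $\|T''\|\leq C$. So $\Id_M$ lies in the point-$\sigma$-weak closure of the set of $\varphi$-preserving, normally $C$-admissible finite-rank maps on $M$. This set is convex, and (F2) completes the proof.
\end{proof}

\section{The wk-$*$ CBAP for graph products}\label{sec:vN}

We now combine the two previous sections.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $M_v$ act on the GNS space $(\calH_v,\xi_v)$ of its state $\varphi_v$, and denote the supremum in the statement by $\Lambda_\Gamma$.

Let $\Gamma_0$ be a finite clique. Repeated use of \eqref{eq:split} shows that the algebras $M_v$, $v\in\Gamma_0$, generate a copy of their von Neumann algebraic tensor product in $\calM$. The graph product of the maps $\Id_{M_v}$ for $v\in\Gamma_0$ and $\varphi_v(\cdot)1$ for $v\notin\Gamma_0$ is a normal conditional expectation onto this copy. So $\Lambda_*(\calM)\geq\Lambda_\Gamma$ by (F3) and (F4).

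For the converse let $\Lambda_\Gamma<C<\infty$. Let $S\subseteq V\Gamma$ be finite and $0\leq r<1$. Choose $C_v>\Lambda_*(M_v)$ for $v\in S$, and $C_v=1$ for $v\notin S$, in such a way that $C_\Gamma<C$. For $v\in S$ let $T_v$ be a member of the net that Theorem \ref{thm:approx} provides for the constant $C_v$. For $v\notin S$ let $T_v=\varphi_v(\cdot)1$. By Theorem \ref{thm:product} and Corollary \ref{cor:truncate},
\[
\Psi=(*_{v,\Gamma}T_v)\circ\Phi_{S,r,n}
\]
is a normal map on $\calM$, and $\|\Psi\|_{cb}\leq C$ for large $n$. It sends every reduced operator into the span of the products of at most $n$ elements of the spaces $T_v(M_v)$, $v\in S$. This span is finite-dimensional, so $\Psi$ has finite rank by normality.

By Lemma \ref{lem:adm}(i), $a\xi_v\mapsto T_v(a)\xi_v$ extends to a pointed contraction on $\calH_v$. On each $\oH_{\ww}$, the map $x\Omega\mapsto\Psi(x)\Omega$ is zero or $r^{|\ww|}$ times a tensor product of these contractions. Hence $\|\Psi(x)\Omega\|\leq\|x\Omega\|$, first on the span of the reduced operators and then on $\calM$.

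Finally, if $a_1\cdots a_d$ is a reduced operator with letters in $S$ and $d\leq n$, then
\[
\Psi(a_1\cdots a_d)\Omega=r^d\,T_{v_1}(a_1)\xi_{v_1}\otimes\cdots\otimes T_{v_d}(a_d)\xi_{v_d}.
\]
By the choice of $S$, $r$, $n$ and the $T_v$, we can make this arbitrarily close to $a_1\cdots a_d\Omega$ for finitely many reduced operators at once. The vector $\Omega$ is cyclic, so Lemma \ref{lem:L2} gives $\Lambda_*(\calM)\leq C$.

The statement for groups follows, because $\Lambda(G)=\Lambda_*(L(G))$ and the von Neumann algebra of a graph product of groups is the graph product of the group von Neumann algebras \cite{CF}.
\end{proof}

\begin{corollary}
The wk-$*$ CCAP is preserved under graph products over arbitrary simple graphs. The wk-$*$ CBAP of von Neumann algebras and weak amenability of discrete groups are preserved under graph products over finite simple graphs.
\end{corollary}

\begin{example}
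Let $n\geq2$ and let each $G_v$ be a lattice in $\mathrm{Sp}(1,n)$, so that $\Lambda(G_v)=2n-1$ by \cite{CH}. If the largest clique of $\Gamma$ has $k$ vertices, the graph product has constant $(2n-1)^k$. For fixed $n$, the group von Neumann algebra thus determines $k$.
\end{example}

\section{The CBAP for reduced graph products}\label{sec:Cstar}

Theorem \ref{thm:approx} has no direct analogue for maps from a $\Cstar$-algebra $A$ to itself, as Example \ref{ex:strict} will show. We therefore map into $A^{**}$, and return by local reflexivity after forming the graph product.

\subsection{Maps to and from the bidual}
Let $A\subseteq B(\calH)$ be in the GNS representation of $\varphi=\omega_\xi$, and put $M=A''$. Let $\sigma:A^{**}\to M$ be the normal extension of the inclusion. It identifies $M$ with $zA^{**}$ for a central projection $z$. We represent $A^{**}=M\oplus z^\perp A^{**}$ faithfully and normally on a space $\calK=\calH\oplus\calH'$, and put $\eta=\xi\oplus0$. Then $\omega_\eta=\omega_\xi\circ\sigma$ on $A^{**}$.

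\begin{lemma}\label{lem:to}
Let $C>\max\{\Lambda(A),\Lambda_*(M)\}$. There is a net of $C$-admissible finite-rank maps $T_i:A\to A^{**}\subseteq B(\calK)$ such that $\omega_\eta\circ T_i=\varphi$ and $T_i(a)\to a$ $\sigma$-strongly in $A^{**}$ for all $a\in A$.
\end{lemma}
\begin{proof}
Take maps $T_i'$ on $M$ from Theorem \ref{thm:approx}. Take finite-rank maps $T_i''$ on $A$ that converge to $\Id_A$ pointwise in norm, with $\sup_i\|T_i''\|_{cb}<C$. We may use one index set for both nets. Adding $\varphi(\cdot)(1-T_i''(1))$ to $T''_i$ and passing to a tail, we may assume that $T_i''$ is unital with $\|T_i''\|_{cb}\leq C$. Put $T_i(a)=T_i'(za)\oplus z^\perp T_i''(a)$ and apply Lemma \ref{lem:adm}(iii).
\end{proof}

\begin{lemma}\label{lem:from}
Suppose that $\Lambda(A)<\infty$. There is a net of u.c.p.\ maps $\theta_i:A^{**}\to B(\calH)$ with $\omega_\xi\circ\theta_i=\omega_\eta$ and the following property. For each $x\in A^{**}$ there are elements $x^{(i)}\in A$ with $\|x^{(i)}\|\leq\|x\|$ such that
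\[
x^{(i)}\to x\quad\sigma\text{-strongly in }A^{**}\qquad\text{and}\qquad\|\theta_i(x)-x^{(i)}\|\to0 .
\]
\end{lemma}
\begin{proof}
The indices are the triples $i=(F,O,N)$, where $F=F^*\subseteq A^{**}$ is finite, $O$ is a convex $\sigma$-strong neighbourhood of $0$, and $N\geq1$. Fix such a triple. Let $E$ be the operator system spanned by $1$, $F$ and the elements $x^*x$ with $x\in F$. By (F5) and (F1) there is a net of u.c.p.\ maps $\kappa:A^{**}\to B(\calH)$ with $\kappa(E)\subseteq A$, such that $\kappa(x)\to x$ $\sigma$-weakly in $A^{**}$ for $x\in E$. For $x\in F$ the Schwarz inequality $\kappa(x)^*\kappa(x)\leq\kappa(x^*x)$ is an inequality in $A$. So in $A^{**}$
\[
(\kappa(x)-x)^*(\kappa(x)-x)\leq\kappa(x^*x)-\kappa(x)^*x-x^*\kappa(x)+x^*x\longrightarrow0
\]
$\sigma$-weakly. That is, $\kappa(x)\to x$ $\sigma$-strongly for $x\in F$.

Let $p_1$ be the projection onto $\CC\xi$. Given a finite-rank projection $p_k$ on $\calH$, choose $\kappa_k$ in the net such that $\kappa_k(x)-x\in O$ and $\|p_k(\kappa_k(x)-\sigma(x))p_k\|\leq1/N$ for all $x\in F$. Then choose a finite-rank projection $p_{k+1}\geq p_k$ whose range contains $\kappa_k(F)p_k\calH$. Define
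\[
\theta_i=\frac1N\sum_{k=1}^N\big(p_k\sigma(\cdot)p_k+p_k^\perp\kappa_k(\cdot)p_k^\perp\big),\qquad x^{(i)}=\frac1N\sum_{k=1}^N\kappa_k(x)\quad(x\in F),
\]
and $x^{(i)}=0$ for $x\notin F$. Then $\theta_i$ is u.c.p.\ and $\omega_\xi\circ\theta_i=\omega_\xi\circ\sigma$. For $x\in F$ we have $x^{(i)}-x\in O$, and Lemma \ref{lem:average} gives $\|\theta_i(x)-x^{(i)}\|\leq1/N+2\|x\|/\sqrt N$.
\end{proof}

\subsection{The bound for the reduced graph product}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $C$ be a real number larger than the supremum in the statement. Fix a finite set $F$ of reduced operators, a finite set $G\subseteq\calA^*$ and $\delta>0$. By (F2) and norm density, it suffices to find a finite-rank map $\Psi':\calA\to\calA$ with $\|\Psi'\|_{cb}\leq C$ and
\begin{equation}\label{eq:goal}
|\omega(\Psi'(x)-x)|<\delta\qquad(x\in F,\ \omega\in G).
\end{equation}

Let $S$ be the finite set of vertices that occur in $F$. Choose constants $C_v>\max\{\Lambda(A_v),\Lambda_*(M_v)\}$ for $v\in S$, and $C_v=1$ for $v\notin S$, with $C_\Gamma<C$. Let $\iota_v:A_v^{**}\to\calA^{**}$ be the normal extension of $\lambda_v$. Multiplication is $\sigma$-strongly continuous on bounded sets. So we can choose $r<1$ and, for $v\in S$, $C_v$-admissible maps $T_v:A_v\to A_v^{**}$ from Lemma \ref{lem:to} such that
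\begin{equation}\label{eq:close}
\big|\omega\big(r^d\,\iota_{v_1}(T_{v_1}(a_1))\cdots\iota_{v_d}(T_{v_d}(a_d))-x\big)\big|<\delta
\end{equation}
for all $x=a_1\cdots a_d\in F$ and $\omega\in G$. For $v\notin S$ put $T_v=\varphi_v(\cdot)1$.

Let $\calB$ be the graph product of the $\Cstar$-algebras $A_v^{**}\subseteq B(\calK_v)$ with respect to the vectors $\eta_v$. Take $n$ larger than the lengths of the operators in $F$, and so large that
\[
\Psi=(*_{v,\Gamma}T_v)\circ\Phi_{S,r,n}:\calA\to\calB
\]
satisfies $\|\Psi\|_{cb}<C$. The range of $\Psi$ lies in the span of finitely many linearly independent reduced operators $y_1,\ldots,y_l\in\calB$. So $\Psi=\sum_jf_j(\cdot)y_j$ with $f_j\in\calA^*$.

Apply Lemma \ref{lem:from} at every vertex and pass to the product net. Theorem \ref{thm:product} gives complete contractions $\theta_i=*_{v,\Gamma}\theta_{v,i}:\calB\to B(\calF(\calH))$. For a reduced operator $y=b_1\cdots b_d\in\calB$, with a fixed factorization, put $y^{(i)}=b_1^{(i)}\cdots b_d^{(i)}\in\calA$. Then
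\begin{equation}\label{eq:return}
\|\theta_i(y)-y^{(i)}\|\to0,\qquad y^{(i)}\to\iota_{v_1}(b_1)\cdots\iota_{v_d}(b_d)\quad\sigma\text{-strongly in }\calA^{**}.
\end{equation}
Define finite-rank maps $\Psi_i=\sum_jf_j(\cdot)y_j^{(i)}$ on $\calA$. We have $\|\Psi_i-\theta_i\circ\Psi\|_{cb}\to0$, so eventually $\|\Psi_i\|_{cb}\leq C$.

Let $x=a_1\cdots a_d\in F$. Then $\Psi(x)=r^dy$ for the reduced operator $y=T_{v_1}(a_1)\cdots T_{v_d}(a_d)$ of $\calB$, and hence $\|\Psi_i(x)-r^dy^{(i)}\|\to0$. By \eqref{eq:return} and \eqref{eq:close}, the map $\Psi'=\Psi_i$ satisfies \eqref{eq:goal} for large $i$. This proves the inequality.

If $A_v$ is nuclear, then $A_v^{**}$ is semidiscrete \cite[Chapter 9]{BO}, and so is its direct summand $M_v$. In that case $\Lambda(A_v)=\Lambda_*(M_v)=1$.
\end{proof}

\begin{remark}\label{rem:Borst}
Theorem \ref{thm:A} contains the main theorem of \cite{Borst}. Indeed, a u.c.p.\ extension for the CCAP provides finite-rank maps $V_j\to\Id_A$ with $\limsup_j\|V_j\|_{cb}=1$, whose $L_2$-distance to state-preserving u.c.p.\ maps tends to $0$. So $A$ has the CCAP, and eventually
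\begin{equation}\label{eq:L2bound}
\|V_j(a)\xi\|\leq2\|a\xi\|\qquad(a\in A).
\end{equation}
The normal extensions $V_j:A^{**}\to A$ satisfy $\|V_j(x)\xi\|\leq2\|\sigma(x)\xi\|$. In particular $V_j(za)\xi=V_j(a)\xi\to a\xi$. Lemma \ref{lem:L2}, applied to the restrictions to $M=zA^{**}$, gives $\Lambda_*(M)=1$.
\end{remark}

\begin{example}\label{ex:strict}
Let $A=C_r^*(\FF_2)$. Let $\pi$ be an irreducible representation of $A$, which is faithful as $A$ is simple. Put $\varphi=\Tr(\rho\,\pi(\cdot))$ for an injective density operator $\rho$. Then $\varphi$ is faithful and $M\cong B(\ell^2)$. By \cite{DH} we have $\Lambda(A)=1$, so Theorem \ref{thm:A} gives the CCAP for all graph products of copies of $(A,\varphi)$.

However, $(A,\varphi)$ has no u.c.p.\ extension for the CCAP. Suppose that finite-rank maps $V_j\to\Id_A$ satisfy \eqref{eq:L2bound} and $\limsup_j\|V_j\|_{cb}=1$. As $\varphi$ is faithful, the coefficient functionals of $V_j$ are continuous for the norm $\|a\xi\|$, and hence normal. By Kaplansky's theorem, $V_j$ extends to a map $M\to A$ with the same cb-norm. A cluster point of these extensions is a u.c.p.\ map $B(\ell^2)\to A^{**}$ that fixes $A$. So $C_r^*(\FF_2)$ would have the weak expectation property, which is false \cite{Lance}. By Lemma \ref{lem:adm}(i), the same argument shows that $A^{**}$ cannot be replaced by $A$ in Lemma \ref{lem:to}.
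\end{example}

\section{Necessity of the condition on the weak closure}\label{sec:necessity}

In this section we recover approximations of $\pi_\varphi(A)''$ from approximations of a free product. We use that every diffuse $\sigma$-finite von Neumann algebra has a faithful normal state with diffuse centralizer \cite[Lemma 2.1]{HU}.

\begin{proof}[Proof of Theorem \ref{thm:C}]
We keep the notation $\calH,\xi,M,\sigma$ of Section \ref{sec:Cstar} and regard $M$ as a direct summand of $A^{**}$. Let $e$ be the projection onto $\CC\xi$. Let $\calA\subseteq B(\calF)$ be the reduced free product, and let $\lambda:B(\calH)\to B(\calF)$ be the representation at the vertex of $A$. Let $J:\calH=\CC\Omega\oplus\oH\to\calF$ be the inclusion. Then $y\mapsto J^*yJ$ is the conditional expectation of $\calA$ onto $A$, so $\Lambda(A)\leq\Lambda(\calA)$. In view of Theorem \ref{thm:A}, it remains to prove that $\Lambda_*(M)\leq C$ whenever $C>\Lambda(\calA)$.

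Let $s\in M$ be the support of $\omega_\xi$, and let $N$ be the diffuse direct summand of $sMs$. Its unit $f$ is the product of $s$ and a central projection of $M$. By (F4) we may assume that $N\neq0$, and it suffices to prove $\Lambda_*(N)\leq C$. Fix a faithful normal state $\psi$ on $N$ with diffuse centralizer, and write $\|x\|_\psi=\psi(x^*x)^{1/2}$. Fix finite-rank maps $T_i\to\Id_{\calA}$ with $\|T_i\|_{cb}\leq C$.

\medskip
1) We define maps on $A$. Let $b\in C(\TT)$ be a tent function of height $1$, and put $t=\tau(b^2)^{1/2}$. Then $0\leq b\leq1$ and $\tau(b)\leq2t^2$, and $t$ can be made arbitrarily small. Define
\[
Z_i(y)=t^{-2}J^*T_i(y)bJ\quad(y\in\calA),\qquad R_i(a)=Z_i(ab)\quad(a\in A).
\]
As $J^*b^2J=t^2$, we have $\|Z_i\|_{cb}\leq C/t$, and the finite-rank maps $R_i:A\to A$ converge to $\Id_A$ pointwise in norm.

Let $c=b^{1/2}$, and let $c'$ be the operator on $\calF$ by which $c$ acts on the right end of the words. Since $C(\TT)$ is abelian, $c'$ commutes with $\calA$. Also $c'\Omega=c\Omega$ and $\|c'J\|^2=\|c\Omega\|^2=\tau(b)$. Hence $Z_i(y)\xi=t^{-2}J^*c'T_i(y)c\Omega$ has norm at most $2C\|y\|$.

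The projection $\lambda(e^\perp)$ maps onto the words that start with the vertex of $A$. So $\lambda(e^\perp)b^2\lambda(e^\perp)=t^2\lambda(e^\perp)$, and we have
\begin{equation}\label{eq:ab}
ab=a\lambda(e^\perp)b+\lambda(ae)b,\qquad\|\lambda(e^\perp)b\|\leq t.
\end{equation}
In particular $\|ab\|\leq t\|a\|+\|a\xi\|$. Extend $R_i$ to a normal map $A^{**}\to A\subseteq B(\calH)$. By Kaplansky's theorem we get, for $x\in A^{**}$,
\begin{equation}\label{eq:two}
\|R_i(x)\|\leq\frac Ct\big(t\|x\|+\|\sigma(x)\xi\|\big),\qquad\|R_i(x)\xi\|\leq2C\big(t\|x\|+\|\sigma(x)\xi\|\big).
\end{equation}

\medskip
2) We remove the factor $1/t$ from the cb-norm. Write $f=f_1+\cdots+f_l$, where the $f_k$ are projections in the centralizer of $\psi$ with $\|f_k\xi\|\leq t^2$. Define normal finite-rank maps on $N$ by
\[
R_i'(x)=\sum_{k=1}^lfR_i(xf_k)f_k .
\]
We claim that $\|R_i'\|_{cb}\leq C(1+t)$. Extend $Z_i$ to a map $B(\calF)\to B(\calH)$ with the same cb-norm. Let $\alpha:A^{**}\to B(\calH)$ be the normal extension of $a\mapsto Z_i(a\lambda(e^\perp)b)$, and put $\gamma(y)=Z_i(\lambda(y)b)$ for $y\in B(\calH)$. Then $\|\alpha\|_{cb}\leq C$, $\|\gamma\|_{cb}\leq C/t$ and
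\[
R_i(x)=\alpha(x)+\gamma(\sigma(x)e)\qquad(x\in A^{**}).
\]
Indeed, this holds on $A$ by \eqref{eq:ab}. Both sides are normal, since the last term is a bounded linear function of the vector $\sigma(x)\xi$.

The row and the column with entries $f_k$ have norm $1$. So $x\mapsto\sum_k\alpha(xf_k)f_k$ has cb-norm at most $C$. Next write $\gamma=V^*\pi(\cdot)W$, where $\pi$ is a representation of $B(\calH)$ and $\|V\|\|W\|\leq C/t$. For $x\in N$ we have $\sum_k\gamma(xf_ke)f_k=V^*\pi(x)Y$, where $Y=\sum_k\pi(f_ke)Wf_k$. Moreover
\[
Y^*Y=\sum_kf_kW^*\pi(ef_ke)Wf_k\leq t^4\|W\|^2 .
\]
So this part has cb-norm at most $Ct$, and the claim follows.

\medskip
3) We estimate the distance to the identity. For a contraction $y\in N$ put $w_i(y)=f(R_i(y)-y)f\in N$. Choose a contraction $a\in A$ with $\|(y-a)\xi\|\leq t$. On $\calH$ we have
\[
R_i(y)-y=R_i(y-a)+(R_i(a)-a)+\sigma(a-y),
\]
where $y-a$ is formed in $A^{**}$. Recall that $f\xi$ is the image of $\xi$ under a central projection of $M$, so that $\|w_i(y)\xi\|\leq\|(R_i(y)-y)\xi\|$. By \eqref{eq:two} we therefore have, for large $i$,
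\[
\|w_i(y)\|\leq6C,\qquad\|w_i(y)\xi\|\leq8Ct .
\]
Put $\delta(t)=\sup\{\|w\|_\psi:w\in N,\ \|w\|\leq6C,\ \|w\xi\|\leq8Ct\}$. As $\xi$ is separating for $N$, we have $\delta(t)\to0$ as $t\to0$.

Let $x\in N$ be a contraction. Then $R_i'(x)-x$ is the average of the elements $w_i(xu)u$ over the $2^l$ symmetries $u=\sum_k\pm f_k$. These lie in the centralizer of $\psi$, so $\|wu\|_\psi=\|w\|_\psi$ for $w\in N$. Hence
\[
\limsup_i\|R_i'(x)-x\|_\psi\leq\delta(t).
\]
Letting $t\to0$, we see that $\Id_N$ is a point-$\sigma$-strong limit of maps $(1+t)^{-1}R_i'$. These have cb-norm at most $C$ by Step 2, so $\Lambda_*(N)\leq C$.
\end{proof}

\begin{corollary}
For a unital $\Cstar$-algebra $A$ with a GNS-faithful state $\varphi$, the following are equivalent.
\begin{enumerate}
\item $A$ has the CCAP and $\pi_\varphi(A)''$ has the wk-$*$ CCAP.
\item Every reduced graph product whose vertex algebras are copies of $(A,\varphi)$ or nuclear $\Cstar$-algebras with GNS-faithful states has the CCAP.
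\item The reduced free product $(A,\varphi)*(C(\TT),\tau)$ has the CCAP.
\end{enumerate}
\end{corollary}
\begin{proof}
Theorem \ref{thm:A} gives (1)$\Rightarrow$(2), the implication (2)$\Rightarrow$(3) is a special case, and Theorem \ref{thm:C} gives (3)$\Rightarrow$(1).
\end{proof}

\end{document}
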